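# SL(n) equivariant valuations on polytopes: all representations, and a Dehn invariant in Milnor K-theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify SL(n) equivariant valuations on polytopes with values in an arbitrary finite-dimensional representation, and hence tensor valuations of every order, variance and symmetry type. On all polytopes, and on polytopes containing the origin, no regularity is assumed. On polytopes containing the origin in their interiors we assume measurability, and new families of valuations appear. For real valuations on the latter class we also remove measurability, which solves a problem stated by Ludwig. Besides the constants, volume and polar volume there is exactly one further invariant. It takes values in the Milnor K-group $K_n^M(\mathbb R)\otimes\mathbb Q$.

## 1. Introduction

Let $n\ge2$. Let $\mathcal P^n\supset\mathcal P^n_o\supset\mathcal P^n_{(o)}$ denote the convex polytopes in $\mathbb R^n$, those containing the origin $o$, and those containing $o$ in their interiors. We write $[\,\cdots]$ for convex hulls and $P^*$ for the polar of $P$. A map $Z$ on one of these classes is a *valuation* if
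$$Z(P)+Z(Q)=Z(P\cup Q)+Z(P\cap Q)$$
whenever all four sets belong to the class. If $Z$ takes values in a representation $V$ of $\mathrm{SL}(n)$, it is *equivariant* if $Z(gP)=gZ(P)$ for all $g\in \mathrm{SL}(n)$. Representations are real, continuous and finite-dimensional. Measurable means Borel measurable.

### Previous results

On $\mathcal P^n_{(o)}$, following Ludwig [L1, L2], Haberl and Parapatits [HP1, HP2, HP3] classified the measurable equivariant valuations with values in *symmetric* tensors. In the scalar case these are spanned by $1$, $\operatorname{vol}P$ and $\operatorname{vol}P^*$. Ludwig [L3, §2.1] states the scalar classification without measurability as an open problem.

On $\mathcal P^n_o$ and $\mathcal P^n$, classifications without regularity assumptions are known for scalars [LR], covariant and contravariant vectors [ZM, LMW], and symmetric contravariant and covariant tensors [TLL, ZC]. Without symmetry, the best result is due to Li and Ma [LM] and covers contravariant tensors of order at most $n$.

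### New results

For a non-increasing $\lambda\in\mathbb Z^n$, let $V_\lambda$ be the irreducible rational representation of $\mathrm{GL}(n)$ with highest weight $\lambda$. Thus $V_{(1,0,\dots,0)}=\mathbb R^n$. Put
$$\Lambda_n=\{0\}\cup\{\lambda:\ \text{all }\lambda_i\ne0,\ \ \lambda_2\le 1,\ \ \lambda_{n-1}\ge-1\}.$$
So all entries of a nonzero $\lambda\in\Lambda_n$, except possibly the first and last, are $\pm1$. Let $Z_0=1$. For each nonzero $\lambda\in\Lambda_n$ we construct in §3 a nonzero continuous $V_\lambda$-valued valuation $Z_\lambda$ on the convex bodies containing $o$ in their interiors. It satisfies
$$Z_\lambda(gK)=\operatorname{sgn}(\det g)\,gZ_\lambda(K),\qquad g\in \mathrm{GL}(n).\tag{1}$$

**Theorem A.** *Let $V$ be any representation of $\mathrm{SL}(n)$. The measurable equivariant valuations $\mathcal P^n_{(o)}\to V$ are exactly the finite sums*
$$\sum_{\lambda\in\Lambda_n}A_\lambda\circ Z_\lambda,\qquad A_\lambda\in\operatorname{Hom}_{\mathrm{SL}(n)}(V_\lambda,V),$$
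*and the $A_\lambda$ are unique. By density, the same holds for continuous valuations on convex bodies containing $o$ in their interiors.*

In terms of the fundamental weights $\varpi_i$, an irreducible $V$ admits a nonzero such valuation exactly when its highest weight is
$$a\varpi_1,\qquad b\varpi_{n-1}\qquad\text{or}\qquad a\varpi_1+2\varpi_k+b\varpi_{n-1}\qquad(a,b\ge0,\ 1\le k<n).$$
For instance, the weight $2\varpi_2$ gives a valuation with values in algebraic curvature tensors. Theorem A is a centro-affine counterpart of the Alesker–Bernig–Schuster decomposition [ABS].

Next let $\mathbb K_m=K_m^M(\mathbb R)\otimes\mathbb Q$. This is the $\mathbb Q$-vector space generated by symbols $\{t_1,\dots,t_m\}$ with $t_i\in\mathbb R^\times$. The symbols are homomorphisms in each entry and vanish if some $t_i+t_{i+1}=1$.

Triangulate $P\in\mathcal P^n_{(o)}$ by positively ordered simplices $[v_0,\dots,v_n]$ whose facet hyperplanes miss $o$. In each simplex write $o=\sum\beta_iv_i$ with $\sum\beta_i=1$, and put
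$$D(P)=\sum_{\text{simplices}}\Big\{\frac{\beta_0}{\beta_1},\dots,\frac{\beta_0}{\beta_n}\Big\}\in\mathbb K_n .$$

**Theorem B.** *The element $D(P)$ is independent of the triangulation. A map $Z:\mathcal P^n_{(o)}\to\mathbb R$ is an $\mathrm{SL}(n)$ invariant valuation if and only if*
$$Z(P)=c+\zeta_1(\operatorname{vol}P)+\zeta_2(\operatorname{vol}P^*)+\kappa(D(P))$$
*with $c\in\mathbb R$ and additive maps $\zeta_1,\zeta_2:\mathbb R\to\mathbb R$ and $\kappa:\mathbb K_n\to\mathbb R$. These data are unique.*

The last term is nontrivial. Any derivations $\partial_1,\dots,\partial_n$ of the field $\mathbb R$ give an additive map $\kappa\{t_1,\dots,t_n\}=\det(\partial_it_j/t_j)$. For algebraically independent $t_j$ one can choose $\partial_it_j=\delta_{ij}$.

To state the last theorem, let $F$ be an $(n-1)$-polytope with $o\notin\operatorname{aff}F$, and define $\xi_F$ by $\xi_F\cdot x=1$ on $F$. Let $\operatorname{pr}$ be the equivariant projection of $\operatorname{Sym}^p\mathbb R^n\otimes\operatorname{Sym}^q(\mathbb R^n)^*$ onto its trace-free part $V_{(p,0,\dots,0,-q)}$. For $p\ge1$, $q\ge 0$ and additive $\zeta:\mathbb R\to\mathbb R$, put
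$$m^{p,q}(F)=\int_{[o,F]}\operatorname{pr}(x^p\otimes\xi_F^q)\,dx,\qquad m^{0,q}_\zeta(F)=\zeta(\operatorname{vol}[o,F])\,\xi_F^q .$$
For irreducible $V$, let $\mathcal M(V)$ be the span of those of these functions whose target is $\mathrm{SL}(n)$-isomorphic to $V$, regarded as $V$-valued. If $n\ge3$, at most one pair $(p,q)$ occurs.

Let $h_P$ be the support function of $P$, and $F(P,u)$ its face with outer unit normal $u$. For $m\in\mathcal M(V)$ put
$$Z_m^\pm(P)=\sum_{u:\ \pm h_P(u)>0}m(F(P,u)),$$
where faces of dimension less than $n-1$ contribute zero. The facet vector of [LMW] on $\mathcal P^n_o$ is $Z^+_m$ with $m=m^{0,1}_\zeta$.

**Theorem C.** *Let $V$ be irreducible and nontrivial, and let $n\ge3$. The equivariant valuations $\mathcal P^n_o\to V$ are exactly the $Z_m^+$, and the equivariant valuations $\mathcal P^n\to V$ are exactly the $Z_m^++Z_{m'}^-$, where $m,m'\in\mathcal M(V)$. For $n=2$ one must add $cE^+$ and $cE^++c'E^-$, respectively, with $c,c'\in\mathbb R$ and $E^\pm$ as in §5.*

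Together with [LR] and complete reducibility, this covers every $V$. We do not treat non-measurable valuations on $\mathcal P^n_{(o)}$ with nontrivial $V$.

### Facts about representations

Write $|\lambda|=\sum\lambda_i$, $\lambda'=(\lambda_1,\dots,\lambda_{n-1})$, $\lambda^*=(-\lambda_n,\dots,-\lambda_1)$ and $\lambda+j=(\lambda_1+j,\dots,\lambda_n+j)$. We use the following standard facts [GW].

* **(R1)** Every representation of $\mathrm{SL}(n)$ is a sum of $V_\lambda$'s, and these are absolutely irreducible. Those $\mathrm{SL}(n)$-isomorphic to $V_\lambda$ are the $V_{\lambda+j}=V_\lambda\otimes\det^j$, which we identify as vector spaces. Twisting $V_\lambda$ by $g\mapsto g^{-t}$ gives $V_{\lambda^*}$.
* **(R2)** There is a nonzero linear form $\ell$ on $V_\lambda$ that is invariant under lower unitriangular matrices and satisfies $\ell(tv)=t^\lambda\ell(v)$ for diagonal $t$. A rational representation whose dual is generated by such a form is isomorphic to $V_\lambda$.
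* **(R3)** Write $\mathbb R^n=\mathbb R^{n-1}\times\mathbb R$. There is a linear surjection $\pi:V_\lambda\to V_{\lambda'}$ that is invariant under the shears $(y,s)\mapsto(y,s+\eta\cdot y)$ and satisfies $\pi(\operatorname{diag}(h,t)v)=t^{\lambda_n}h\,\pi(v)$.
* **(R4)** $\mathbb R^n\otimes V_\lambda=\bigoplus_i V_{\lambda+e_i}$, summed over those $i$ for which $\lambda+e_i$ is non-increasing.

## 2. Reduction to prisms

Ludwig [L1] reduced valuations on $\mathcal P^n_{(o)}$ to double pyramids. We use their polars, and show that a single fixed direction suffices for generic polytopes. This allows us to pass to the quotient in (R3).

**Lemma 1.** *Let $Y$ be a valuation on $\mathcal P^n_{(o)}$, $n\geq 1$, with values in an abelian group. If $\sum c_i1_{P_i}=0$ almost everywhere, with $c_i\in\mathbb Z$, then $\sum c_iY(P_i)=0$.*

*Proof.* The relation holds off the boundaries of the $P_i$. For any $x$, and $t<1$ close to $1$, the point $tx$ lies on none of these boundaries and $1_{P_i}(tx)=1_{P_i}(x)$. So the relation holds everywhere.

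Put $R=\bigcap P_i$. If $A,B$ and $A\cup B$ are polytopes, then $[R,A]\cup[R,B]=[R,A\cup B]$. For a convex union, the support function of the intersection is the minimum of the two support functions. Hence also $[R,A]\cap[R,B]=[R,A\cap B]$.

Thus $A\mapsto Y([R,A])$ is a valuation on $\mathcal P^n$ that agrees with $Y$ on each $P_i$. By the theorems of Volland and Groemer [S, §6.2], every valuation on $\mathcal P^n$ respects all integer relations among indicator functions. ∎

In particular, a vector-valued valuation $s$ on $\mathcal P^1_{(o)}$ has the form $s([-c,d])=f(c)+g(d)$. If $s(-J)=\varepsilon s(J)$ for all $J$, with $\varepsilon=\pm1$, then for some function $\varphi$
$$s([-c,d])=\varphi(d)+\varepsilon\varphi(c).\tag{2}$$

Let $B\in\mathcal P^{n-1}_{(o)}$. Call a pair of affine functions $(\alpha,\beta)$ on $\mathbb R^{n-1}$ *admissible* if $\alpha\le\beta$ on $B$ and $\alpha(o)<0<\beta(o)$. It defines the *prism*
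$$\Pi(B,\alpha,\beta)=\{(y,s):y\in B,\ \alpha(y)\le s\le\beta(y)\}\in\mathcal P^n_{(o)},$$
with *central fibre* $[\alpha(o),\beta(o)]$. Call $P\in\mathcal P^n_{(o)}$ *generic* if the vertices of $P^*$ have distinct nonzero last coordinates.

**Lemma 2.** *If $P$ is generic, then $1_P$ is almost everywhere an integer combination of indicator functions of prisms.*

*Proof.* Write $P=\{(y,s):\max_i\alpha_i(y)\le s\le\min_j\beta_j(y)\}$. The numbers $\alpha_i(o)<0$ are distinct, and so are the $\beta_j(o)>0$. Let $P'$ be the projection of $P$ to $\mathbb R^{n-1}$. Almost everywhere,
$$1_P=\sum_{i,j}1_{\Pi(P',\alpha_i,\beta_j)}\prod_{k\ne i}1_{\{\alpha_i\ge\alpha_k\}}\prod_{l\ne j}1_{\{\beta_j\le\beta_l\}}.$$
Each factor in the products is almost everywhere $1_C(y)$ or $1-1_C(y)$, where $C$ is $\mathbb R^{n-1}$ or a closed half-space with $o$ in its interior. Expand the products. ∎

**Proposition 3.** *Let $Z:\mathcal P^n_{(o)}\to V_\mu$ be an equivariant valuation, and put $S(B,J)=\pi Z(B\times J)$. There is a function $a(B,\eta)$, additive in $\eta\in\mathbb R^{n-1}$ and a valuation in $B$, such that*
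$$\pi Z(\Pi(B,\alpha,\beta))=S(B,[\alpha(o),\beta(o)])+a(B,\nabla\beta-\nabla\alpha).\tag{3}$$
*For $h\in \mathrm{GL}(n-1)$ and $\delta=\det h$,*
$$S(hB,\delta^{-1}J)=\delta^{-\mu_n}hS(B,J),\tag{4}$$
$$a(hB,\delta^{-1}h^{-t}\eta)=\delta^{-\mu_n}h\,a(B,\eta)\quad\text{if }\delta>0.\tag{5}$$
*If $S=0$ and $a=0$, then $Z=0$. If $Z$ is measurable, then $a$ is linear in $\eta$ and measurable in $B$.*

*Proof.* Fix $B$ and denote the left side of (3) by $Y(\alpha,\beta)$. By Lemma 1,
$$Y(\alpha,\beta)+Y(\tilde\alpha,\tilde\beta)=Y(\alpha,\tilde\beta)+Y(\tilde\alpha,\beta)$$
whenever all four pairs are admissible. Any finitely many $\beta$'s have a common admissible $\alpha$, and vice versa. Hence $Y(\alpha,\beta)=Y_-(\alpha)+Y_+(\beta)$ for some functions $Y_\pm$.

Identify $\eta$ with a linear function. Shear invariance gives
$$Y_+(\beta+\eta)-Y_+(\beta)=Y_-(\alpha)-Y_-(\alpha+\eta)$$
for admissible pairs. This quantity is therefore independent of $\alpha$ and $\beta$. Call it $a(B,\eta)$. It is additive in $\eta$, and (3) follows.

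For all large $R$,
$$a(B,\eta)=\pi Z(\Pi(B,-R,R+\eta))-\pi Z(B\times[-R,R]).$$
This gives the valuation property and the measurability assertions. Applying $\operatorname{diag}(h,\delta^{-1})\in \mathrm{SL}(n)$ gives (4) and (5).

If $S$ and $a$ vanish, then $\pi Z$ vanishes on generic polytopes by Lemmas 1 and 2. For any $P$, the polytope $gP$ is generic for a dense set of $g\in \mathrm{SL}(n)$. So $\pi(gZ(P))=0$ for all $g$, and irreducibility gives $Z(P)=0$. ∎

We use two operations on valuations: $TZ(P)=Z(2P)$ and $Z^*(P)=Z(P^*)$. The data of $TZ$ are $S(2B,2J)$ and $a(2B,\eta)$. The operation $Z\mapsto Z^*$ replaces $V_\mu$ by $V_{\mu^*}$ and inverts eigenvalues of $T$.

## 3. Proof of Theorem A

### 3.1 Construction of $Z_\lambda$

For a convex body $K$ with $o$ in its interior, let
$$N(K)=\{(x,\xi)\in K\times K^*:x\cdot\xi=1\}.$$
We regard it as an $(n-1)$-cycle, namely the image of the normal cycle of $K$ under $(x,u)\mapsto(x,u/(x\cdot u))$. Integration of a smooth form over $N(K)$ is a continuous valuation; see [AF], and [HW] for the centro-affine setting.

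Let $\mathrm{GL}(n)$ act by $g(x,\xi)=(gx,g^{-t}\xi)$. Then $N(gK)=\operatorname{sgn}(\det g)\,g_*N(K)$. This is clear for smooth $K$, where $N(K)$ is a graph over $\partial K$, and follows in general by continuity.

Let $0\neq\lambda\in\Lambda_n$ have $k$ positive entries, and put
$$\omega_\lambda=x_1^{|\lambda_1|-1}\,\xi_n^{|\lambda_n|-1}\;dx_1\wedge\dots\wedge dx_k\wedge d\xi_{k+1}\wedge\dots\wedge d\xi_n .$$
The first exponent is zero if $k=0$, and the second is zero if $k=n$. So $\omega_\lambda$ is closed. It is invariant under lower unitriangular matrices, and $t^*\omega_\lambda=t^\lambda\omega_\lambda$ for diagonal $t$.

Let $W$ be the span of all pullbacks $g^*\omega_\lambda$. By (R2), its dual $W^*$, with the action $(gv)(\omega)=v(g^*\omega)$, is $V_\lambda$. Define $Z_\lambda(K)\in W^*$ by
$$Z_\lambda(K)(\omega)=\int_{N(K)}\theta,\qquad\text{where } d\theta=\omega\text{ on }\mathbb R^{2n}.$$
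The integral is independent of the choice of $\theta$, since $N(K)$ is a cycle. Thus $Z_\lambda$ is a continuous valuation satisfying (1).

To see that $Z_\lambda\ne0$, take boxes $K_1\subset\mathbb R^k$ and $K_2\subset\mathbb R^{n-k}$ around the origin. Split $x=(x',x'')$ and $\xi=(\xi',\xi'')$ accordingly, and project $N(K_1\times K_2)$ to the coordinates $(x',\xi'')$. The image lies in $K_1\times K_2^*$. If $x'$ is interior to $K_1$, then $\xi'=0$ and $\xi''\in\partial K_2^*$. So the image is a cycle supported in $\partial(K_1\times K_2^*)$, and hence a multiple of that boundary.

The multiple is $\pm1$. This is clear if $k=n$. Otherwise, a point with $x'$ interior to $K_1$ and $\xi''$ relatively interior to a facet of $K_2^*$ has exactly one preimage. By Stokes' theorem,
$$Z_\lambda(K_1\times K_2)(\omega_\lambda)=\pm\int_{K_1\times K_2^*}\omega_\lambda .$$
This integral of a monomial is nonzero for suitable boxes.

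### 3.2 Completeness

By (R1) we may take $V=V_\mu$ with $\mu_n=1$. Let $\mathcal V$ be the space of measurable equivariant valuations with values in $V$. We must show that the $Z_{\mu+j}$ with $\mu+j\in\Lambda_n$ form a basis of $\mathcal V$. They are finite in number, and they are independent because $TZ_\lambda=2^{|\lambda|}Z_\lambda$. We use induction on $n$.

Let $n=2$ and $V=\operatorname{Sym}^r\mathbb R^2$. Haberl and Parapatits [HP3, §1] proved that $\dim\mathcal V=3$ for $r=0$ and $\dim\mathcal V=r+1$ for $r\ge1$. The weights in $\Lambda_2$ with $\lambda_1-\lambda_2=r$ are $0$ and $\pm(1,1)$ if $r=0$. If $r\geq1$, they are the $(i,i-r)$ with $-1\le i\le r+1$ and $i\ne0,r$. The numbers agree.

Now let $n\ge3$, and let $Z\in\mathcal V$ have data $S,a$.

**Step 1: the term $a$.** Regard $a(B)=a(B,\cdot)$ as an element of $\mathbb R^{n-1}\otimes V_{\mu'}$. Since $\mu_n=1$, equation (5) says that $a(hB)=h\,a(B)$ for $\det h>0$. In particular $a(2B)=2^{|\mu|}a(B)$.

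By (R4), $a$ has components in spaces $V_\nu$ with $\nu=\mu'+e_i$, and such a component is homogeneous of degree $|\nu|$. By induction it vanishes unless $\nu\in\Lambda_{n-1}$. All entries of $\nu$ are at least $1$ and $\nu_i\ge2$, so this forces $i=1$ and $\mu_2=1$. Hence
$$a=0\quad\text{unless}\quad\mu=(p,1,\dots,1)\text{ for some }p\ge1.$$

**Step 2: the term $S$.** By induction,
$$S(B,J)=\sum_{j:\ \mu'+j\in\Lambda_{n-1}}s_j(J)\,Z_{\mu'+j}(B)$$
with unique coefficients $s_j(J)$. These are measurable valuations in $J$. By (4) and (1), or $Z_0=1$,
$$s_j(tJ)=t^{1+j}s_j(J)\quad(t>0),\qquad s_j(-J)=\varepsilon s_j(J),$$
where the sign $\varepsilon$ depends only on $\mu$ and $j$.

These conditions determine $s_j$ up to a scalar. Indeed, write $s_j$ as in (2). If $\varepsilon=1$, then $\varphi(t)$ is a multiple of $t^{1+j}$. If $\varepsilon=-1$, normalize $\varphi(1)=0$, so that $\varphi(tu)=\varphi(t)+t^{1+j}\varphi(u)$. For $j\ne-1$, symmetry in $t$ and $u$ shows that $\varphi$ is a multiple of $t^{1+j}-1$. For $j=-1$, measurability shows that it is a multiple of $\log t$.

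**Step 3: decomposition by degree.** Doubling $B$ and $J$ multiplies the $j$-th term of $S$ by $2^{|\mu+j|}$, and multiplies $a$ by $2^{|\mu|}$. By Proposition 3, a finite product of distinct operators $T-2^{|\mu+j|}$ annihilates $\mathcal V$. So $\mathcal V$ is the direct sum of the spaces
$$\mathcal V_\lambda=\ker(T-2^{|\lambda|}),\qquad\lambda=\mu+j.$$
For $Z\in\mathcal V_{\mu+j}$ only the $j$-th term of $S$ can be nonzero, and $a=0$ unless $j=0$. Steps 1 and 2 therefore give:

> $(\ast)$ If $\lambda$ is not of the form $(p,1,\dots,1)$, then $\dim\mathcal V_\lambda\le1$, and $\mathcal V_\lambda=0$ unless $\lambda'\in\Lambda_{n-1}$.

**Step 4: polarity.** We have $\mathcal V_\lambda\cong\mathcal V_{\lambda^*}$. The weights $\lambda$ and $\lambda^*$ cannot both have the form $(p,1,\dots,1)$. So $\dim\mathcal V_\lambda\le1$ for every $\lambda$.

Suppose $\mathcal V_\lambda\ne0$. The sets $\Lambda_n$ are stable under $*$. If $\lambda$ or $\lambda^*$ has the form $(p,1,\dots,1)$, then $\lambda\in\Lambda_n$. Otherwise $(\ast)$ applies to both, and gives
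$$(\lambda_1,\dots,\lambda_{n-1})\in\Lambda_{n-1},\qquad(\lambda_2,\dots,\lambda_n)\in\Lambda_{n-1}.$$
These two tuples overlap, so either $\lambda=0$ or no entry of $\lambda$ vanishes. In the latter case the first inclusion gives $\lambda_2\le1$, and the second gives $\lambda_{n-1}\ge-1$. In all cases $\lambda\in\Lambda_n$ and $\mathcal V_\lambda=\mathbb RZ_\lambda$. ∎

## 4. Proof of Theorem B

We use the following facts about Milnor K-theory tensored with $\mathbb Q$; see [M, §§1–2] and [GS, Ch. 7]. Symbols are multiplied by concatenation, and $\mathbb K_0=\mathbb Q$.

* Symbols are alternating and do not depend on the signs of their entries. Moreover $\{t_1,\dots,t_m\}=0$ if $t_1+\dots+t_m=1$.
* For each $q\in\mathbb R\cup\{\infty\}$ there is an additive residue map on symbols of real rational functions. If the $u_i$ are finite and nonzero at $q$, then $\operatorname{res}_q\{f,u_1,\dots,u_m\}=\operatorname{ord}_q(f)\{u_1(q),\dots,u_m(q)\}$.
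* (Weil reciprocity.) If all zeros and poles of the entries of a symbol lie in $\mathbb R\cup\{\infty\}$, its residues sum to zero.

The symbol defining $D$ is modelled on Suslin's cocycle [Su]. Its logarithmic differential with respect to the base point is the canonical form of a simplex, whose additivity is well known [ABL, BFWW].

### 4.1 The invariant $D$

Let $L$ be an oriented affine space of dimension $m$. Let $Q\subset L$ be an $m$-simplex or an $m$-parallelotope. Define rational functions $f_1,\dots,f_m$ on $L$ as follows.

* For a positively ordered simplex with barycentric coordinate functions $b_0,\dots,b_m$, put $f_i=b_0/b_i$.
* For a parallelotope equal to $[0,1]^m$ in positively oriented affine coordinates $y_i$, put $f_i=(1-y_i)/y_i$.

For a point $p$ on no facet hyperplane of $Q$, put $\sigma_p(Q)=\{f_1(p),\dots,f_m(p)\}$. Since symbols are alternating, a relabelling of vertices or coordinates multiplies this symbol by its orientation sign. So $\sigma_p(Q)$ is well defined, and it changes sign with the orientation of $L$. For $m=0$, let $\sigma_p(Q)=\pm1$ be the orientation.

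**Lemma 4.** *Let $Q_j$ be finitely many such polytopes, with $p$ on none of their facet hyperplanes. If $\sum c_j1_{Q_j}=0$ almost everywhere, with $c_j\in\mathbb Z$, then $\sum c_j\sigma_p(Q_j)=0$.*

*Proof.* We use induction on $m$; the case $m=0$ is trivial. Choose a line $r\mapsto p+rw$ that meets all the facet hyperplanes, and meets distinct ones in distinct points. Let $p_F=p+r_Fw$ be its intersection with the hyperplane of a facet $F$. We claim that for each $Q=Q_j$,
$$\sigma_p(Q)=\sum_{F}\{r_F\}\cdot\sigma_{p_F}(F),\tag{6}$$
where the facets $F$ of $Q$ carry the boundary orientation.

Restrict the $f_i$ to the line and consider $\Theta=\{r,f_1,\dots,f_m\}$. Its residue at $0$ is $\sigma_p(Q)$. Its residue at $\infty$ is $-\{f_1(\infty),\dots,f_m(\infty)\}$. This vanishes, because $f_i(\infty)=-1$ for a parallelotope and $\sum_i(-1/f_i(\infty))=1$ for a simplex.

We next check that
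$$\operatorname{res}_{r_F}\Theta=-\{r_F\}\cdot\sigma_{p_F}(F).$$
Both sides change sign with the orientation. After relabelling, we may therefore assume that $F$ is given by $y_1=1$ or by $b_0=0$. The first case is immediate. In the second, use
$$\{b_0/b_1,\dots,b_0/b_m\}=\{b_0/b_1,\ b_1/b_2,\dots,b_1/b_m\}.$$
All other residues vanish, so Weil reciprocity gives (6).

Now sum (6) with coefficients $c_j$, and group the facets by their hyperplanes. Within one hyperplane, $r_F$ and $p_F$ are constant. The signed sum of the indicator functions of the facets in that hyperplane is the jump of $\sum c_j1_{Q_j}$ across it, so it vanishes almost everywhere there. By induction each group contributes zero. ∎

Triangulations as in the definition of $D$ exist: triangulate $\partial P$ and cone from a generic interior point. By Lemma 4, $D$ is well defined, is a valuation, and satisfies
$$D(gP)=\operatorname{sgn}(\det g)D(P)\quad(g\in \mathrm{GL}(n)),\qquad D\Big(\prod_i[-c_i,d_i]\Big)=\Big\{\frac{d_1}{c_1},\dots,\frac{d_n}{c_n}\Big\}.\tag{7}$$
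So all maps listed in Theorem B are invariant valuations.

The terms $\zeta_1(\operatorname{vol}P)$, $\zeta_2(\operatorname{vol}P^*)$ and $c+\kappa(D(P))$ lie in the eigenspaces of $T$ for $2^n$, $2^{-n}$ and $1$. By (7), $D$ vanishes on centred cubes and its values on boxes span $\mathbb K_n$. This proves uniqueness.

Now let $Z$ be any invariant real valuation, and apply Proposition 3 with $\mu=0$. By (5),
$$a(tB,\eta)=a(B,t^n\eta)\quad(t>0),\qquad\text{hence}\qquad a(2B,\eta)=2^na(B,\eta).\tag{8}$$
In particular, $a=0$ for every eigenvector of $T$ with eigenvalue other than $2^n$.

### 4.2 The plane

**Removing the two volumes.** Invariance under $-\mathrm{id}$ gives $a(-B,\eta)=-a(B,\eta)$. By (8) and (2),
$$\begin{aligned}3a([-p,q],\eta)&=a([-2p,2q],\eta)-a([-p,q],\eta)\\&=a([-q,2q],\eta)-a([-p,2p],\eta)=a([-1,2],(q^2-p^2)\eta).\end{aligned}$$
Hence $a(B,\eta)=\zeta_1(\int_B\eta y\,dy)$ for an additive $\zeta_1$. This is also the $a$-term of $\zeta_1\circ\operatorname{vol}$.

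The same argument applied to $Z^*$ gives an additive $\zeta_2$. Additive functions of polar volume have zero $a$-term, by the remark after (8). So after subtracting $\zeta_1(\operatorname{vol}P)+\zeta_2(\operatorname{vol}P^*)$, the $a$-terms of both $Z$ and $Z^*$ vanish. The values of $Z$ and $Z^*$ on a prism now depend only on its base and central fibre.

**Dilation invariance.** Let $I=[-p,q]$ and $J=[-c,d]$. Consider the triangles
$$\Delta_1=[(q,0),(-p,-c),(-p,d)],\qquad\Delta_2=[(-p,0),(q,-c),(q,d)].$$
Both polars are prisms with base $I^*$ and central fibre $J^*$, so $Z(\Delta_1)=Z(\Delta_2)$. The triangles themselves are prisms with base $I$ and central fibres $\frac q{p+q}J$ and $\frac p{p+q}J$. Since $J$ is arbitrary, and $S(I,tJ)=S(tI,J)$ by (4), we obtain
$$S(qI,J)=S(pI,J).$$

Fix $J$ and write $S([-p,q],J)=g(q)-f(p)$. The last identity becomes
$$g(q^2)+f(p^2)=f(pq)+g(pq).$$
So $g(y)+f(x)$ depends only on $xy$. It follows that $f-f(1)$ and $g-g(1)$ are the same homomorphism $\mathbb R_{>0}\to\mathbb R$. Hence $S(I,J)$ is a constant plus a homomorphism in $q/p$. It is invariant under dilations of $I$, and therefore of $J$.

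Write $S(I,J)=c_0+k(q/p,d/c)$ with $k(1,1)=0$. A quarter turn gives $k(u,v)=k(1/v,u)$. Applying this twice gives $k(u,1)=k(1/u,1)$. As $k(\cdot,1)$ is a homomorphism, $k(u,1)=0$, and then $k(1,v)=0$. Thus $k$ is a homomorphism in each variable and is alternating.

**The Steinberg relation.** Take a triangle with counterclockwise vertices in which $o$ has barycentric coordinates $\beta_0,\beta_1,\beta_2>0$. Up to $\mathrm{SL}(2)$ and a dilation it is
$$\{x\ge-\beta_0,\ \ y\ge-\beta_1,\ \ x+y\le\beta_2\}.$$
This is a prism with base $[-\beta_0,\beta_1+\beta_2]$ and central fibre $[-\beta_1,\beta_2]$. So the value of $Z-c_0$ on the triangle is
$$k\Big(\frac{\beta_1+\beta_2}{\beta_0},\frac{\beta_2}{\beta_1}\Big)=k(\beta_0,\beta_1)+k(\beta_1,\beta_2)+k(\beta_2,\beta_0)+k\Big(1+\frac{\beta_2}{\beta_1},\frac{\beta_2}{\beta_1}\Big).$$
This value does not change under cyclic relabelling. The ratios $\beta_2/\beta_1$ and $\beta_0/\beta_2$ can be chosen independently, so $k(1+u,u)$ is constant for $u>0$. It equals $k(2,1)=0$.

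Substituting $t=-u$, $t=1+u$ and $t=1/(1+u)$, we get $k(|t|,|1-t|)=0$ for all real $t\ne0,1$. So $\kappa\{t_1,t_2\}=k(|t_1|,|t_2|)$ defines an additive map on $\mathbb K_2$. By (7) and (8), the valuation $Z-c_0-\kappa\circ D$ has $S=0$ and $a=0$. It vanishes by Proposition 3.

### 4.3 Higher dimensions

Let $n\ge3$. By induction,
$$S(B,J)=c_J+\zeta_J(\operatorname{vol}B)+\tilde\zeta_J(\operatorname{vol}B^*)+\kappa_J(D(B)).$$
By uniqueness, each coefficient is a valuation in $J$. Uniqueness, (4) and (7) also give, for $t\neq0$,
$$c_{tJ}=c_J,\qquad \zeta_{tJ}(v)=\zeta_J(|t|v),\qquad\tilde\zeta_{tJ}(v)=\tilde\zeta_J(v/|t|),\qquad\kappa_{tJ}=\operatorname{sgn}(t)\kappa_J .$$
Doubling $B$ and $J$ thus multiplies the four terms by $1$, $2^n$, $2^{-n}$ and $1$. By (8) and Proposition 3,
$$(T-1)(T-2^n)(T-2^{-n})Z=0.$$
So we may assume that $Z$ is an eigenvector of $T$. Polarity reduces the eigenvalue $2^n$ to $2^{-n}$. In the two remaining cases $a=0$.

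**Eigenvalue $2^{-n}$.** Only $\tilde\zeta_J$ survives. By (2), there is an additive $\zeta$ with $\tilde\zeta_{[-c,d]}(v)=\zeta(v/c+v/d)$. Moreover
$$n\operatorname{vol}(B\times[-c,d])^*=(1/c+1/d)\operatorname{vol}B^*.$$
Proposition 3 gives $Z(P)=n\zeta(\operatorname{vol}P^*)$.

**Eigenvalue $1$.** Only $c_J$ and $\kappa_J$ survive. By (2), $c_J$ is a constant $c_0$, and $\kappa_{[-c,d]}$ is a homomorphism in $d/c$. Hence on the box $\prod[-c_i,d_i]$,
$$Z=c_0+k(d_1/c_1,\dots,d_n/c_n),$$
where $k$ is a homomorphism in each variable and factors through $\mathbb K_{n-1}$ in the first $n-1$ variables. Quarter turns show that $k$ is alternating.

The function $k(|t_1|,\dots,|t_n|)$ vanishes when $t_1+t_2=1$, because $n-1\ge2$. Being alternating, it vanishes whenever $t_i+t_{i+1}=1$. So it defines an additive map $\kappa$ on $\mathbb K_n$.

The valuation $Z-c_0-\kappa\circ D$ is fixed by $T$ and vanishes on boxes. Its $S$-term therefore has the form $c'+\kappa'_J(D(B))$ and vanishes for all boxes $B$. By (7), $c'=0$ and $\kappa'_J=0$. Proposition 3 completes the proof. ∎

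The following consequence shows that $D$ plays the role of the Dehn invariant.

**Corollary.** *For $P,Q\in\mathcal P^n_{(o)}$, the function $1_P-1_Q$ is a rational combination of functions $1_{gR}-1_R$, with $g\in \mathrm{SL}(n)$ and $R\in\mathcal P^n_{(o)}$, if and only if $P$ and $Q$ have the same volume, the same polar volume and the same invariant $D$.*

*Proof.* Necessity follows from Lemma 1. If $1_P-1_Q$ is not such a combination, some $\mathbb Q$-linear functional kills all $1_{gR}-1_R$ but not $1_P-1_Q$. It defines an invariant valuation separating $P$ and $Q$, and Theorem B applies. ∎

## 5. Proof of Theorem C

### 5.1 The examples

Fix a unit vector $u$, a number $h$, and a valuation $\varphi$ on polytopes in the hyperplane $x\cdot u=h$. Assign to $P$ the value $\varphi(F(P,u))$ if $h_P(u)=h$, and $0$ otherwise. This is a valuation on $\mathcal P^n$. Indeed, let $P\cup Q$ be convex.

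* If $h_P(u)=h_Q(u)$, the $u$-faces of $P\cup Q$ and $P\cap Q$ are the union and intersection of those of $P$ and $Q$.
* If $h_P(u)<h_Q(u)$, they are $F(Q,u)$ and $F(P,u)$.

Summing over $u$ and $h$ shows that the $Z_m^\pm$ are valuations. They are clearly equivariant.

For $n=2$ and $V=\operatorname{Sym}^r\mathbb R^2$ with $r\ge1$, put
$$E^+(P)=\tfrac12\sum_{u:\ h_{[o,P]}(u)=0}(v_u^r+w_u^r),\qquad E^-(P)=\tfrac12\sum_{u:\ h_P(u)=0}z_u^r .$$
Here $[v_u,w_u]=F([o,P],u)$, and $z_u$ is the point of $F(P,u)$ nearest to $o$. Each sum has at most two nonzero terms. The same argument shows that $E^\pm$ are equivariant valuations. We have $E^+([o,v])=E^-(\{v\})=v^r$. Both $Z_m^-$ and $E^-$ vanish on polytopes containing $o$.

### 5.2 Simplex functions

As in [LR, LMW], inclusion–exclusion reduces the problem to simplices. First, $Z(\{o\})$ is an invariant vector, so it is zero. Any other polytope containing $o$ has a triangulation by simplices $[o,v_1,\dots,v_k]$ with linearly independent $v_i$.

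If $o\notin P$, let $\Gamma$ be the part of $P$ visible from $o$, and let $C$ be the union of the segments from $o$ to $\Gamma$. Then $1_P=1_{[o,P]}-1_C+1_\Gamma$, and $\Gamma$ is a union of faces whose affine hulls miss $o$.

So $Z$ is determined on $\mathcal P^n_o$ by the function $Z([o,v_1,\dots,v_k])$. On $\mathcal P^n$ it is determined by this function together with $Z([v_1,\dots,v_k])$. Both are *simplex functions*: symmetric, equivariant, $V$-valued functions $f$ of linearly independent tuples of length $1\le k\le n$ such that
$$f(v,w,\dots)+f(u,\dots)=f(v,u,\dots)+f(u,w,\dots)\tag{9}$$
for $u$ in the open segment $(v,w)$. The dots stand for the same vectors in each term.

It suffices to prove the following.

**Claim.** *Every simplex function vanishes on tuples of length $k<n$ and equals $m([v_1,\dots,v_n])$ on $n$-tuples, for some $m\in\mathcal M(V)$. For $n=2$, this holds provided that it vanishes on single vectors.*

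Indeed, we first subtract a $Z_m^+$ to make $Z$ vanish on $\mathcal P^n_o$. We then subtract a $Z_{m'}^-$ to make it vanish on all $[v_1,\dots,v_k]$. For $n=2$, the value $f(v)$ is fixed by the stabilizer of $v$, so $f(v)=cv^r$. The proviso is then met at each stage by first subtracting a multiple of $E^+$ or $E^-$.

### 5.3 Short tuples

Let $n\ge3$. For symmetric tensors, a similar polynomial argument appears in [ZC].

For $k<n$, the function $f$ on $k$-tuples is a polynomial. To see this, suppose a $k\times k$ minor $\Delta$ of $(v_1,\dots,v_k)$ is nonzero. Complete the tuple to a matrix $g\in \mathrm{SL}(n)$ by standard basis vectors, one of them divided by $\pm\Delta$. Then $f(v_1,\dots,v_k)=gf(e_1,\dots,e_k)$ is a polynomial divided by a power of $\Delta$. There are at least two minors, and distinct minors are coprime, so $f$ is a polynomial.

For $2\le k<n$, put $w=v+t(u-v)$ in (9). This gives a polynomial identity, so we may set $t=0$ and get $f(v,v,\dots)+f(u,\dots)=2f(v,u,\dots)$. The case $u=v$ gives $f(v,v,\dots)=f(v,\dots)$. Thus
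$$2f(v,u,\dots)=f(v,\dots)+f(u,\dots).\tag{10}$$
It remains to show that $f$ vanishes on single vectors.

If $n\ge4$, then (10) gives $4f(v,w,y)=f(v)+f(w)+2f(y)$. By symmetry $f(v)$ is constant. It is then an invariant vector, hence zero.

Let $n=3$, and suppose $f(v)\not\equiv0$. This is an equivariant polynomial map into an irreducible representation, so we may identify $V=\operatorname{Sym}^p\mathbb R^3$ and $f(v)=v^p$, with $p\ge1$. Let $A:V\to\mathbb R^3$ be the linear map $x^p\mapsto(x_1+x_2+x_3)^{p-1}x$.

For a triangle in the plane $x_1+x_2+x_3=1$, the vector $Af$ is fixed by the linear map that permutes the vertices cyclically. So it is a multiple of the sum of the vertices. Now apply $A$ to (9) for the triple $(e_1,e_2,e_3)$ and $u=(e_1+e_2)/2$. The form $x_1+x_2-2x_3$ kills the three terms coming from triangles. It does not kill $Af(u,e_3)=(u+e_3)/2$. This is a contradiction.

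### 5.4 Full tuples

Now let $n\geq 2$, and let $f$ vanish on tuples of length less than $n$. Regard $n$-tuples as matrices. Put $\Phi=\operatorname{sgn}(\det)f$, and $\Phi=0$ on singular matrices. Then $\Phi$ is alternating. By (9),
$$\Phi(v,w,\dots)=\Phi(v,u,\dots)+\Phi(u,w,\dots)\tag{11}$$
for invertible $(v,w,\dots)$ and *every* $u$ on the line through $v$ and $w$. Write $V=V_\mu$ and take $\ell$ from (R2). For invertible diagonal $t$, equivariance gives
$$\ell\Phi(t)=t^\mu\psi(\det t)$$
for some function $\psi$ on $\mathbb R^\times$.

**The function $\psi$ determines $f$.** Suppose $\psi=0$. Then $\ell\Phi$ vanishes on lower triangular matrices. Define the *level* of a nonzero vector as the index of its first nonzero coordinate. If $\ell\Phi\ne0$, choose a matrix on which it is nonzero and for which the sum of the levels of the columns is maximal.

Two columns $v,w$ have the same level $i$, since otherwise the matrix is lower triangular up to the order of its columns. We may assume $v_i\ne w_i$. Indeed, we can replace $(v,w)$ by $(\tau v,w/\tau)$ with $\tau$ near $1$, because $\Phi$ is continuous on $\mathrm{SL}(n)$-orbits. The line through $v$ and $w$ then contains a vector $u$ of higher level, and (11) contradicts maximality. So $\ell\Phi=0$, and $\Phi=0$ by irreducibility.

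**Restrictions on $\psi$.** Fix $i<n$ and put $r=\mu_i-\mu_{i+1}$, $X=e_i$ and $Y=e_{i+1}$. Under the copy of $\mathrm{SL}(2)$ acting on $X$ and $Y$, the form $\ell$ generates an irreducible representation of dimension $r+1$. So there is an $\mathrm{SL}(2)$-equivariant map $\rho$ from $V$ to the forms of degree $r$ in $X,Y$, such that $\ell(v)$ is the coefficient of $X^r$ in $\rho(v)$. Put
$$\gamma(s)=\rho\,\Phi(e_1,\dots,e_{i-1},X,X+sY,e_{i+2},\dots,e_n).$$
Let $U_s$ be the substitution $X\mapsto X+sY$. By (11),
$$\gamma(s+t)=\gamma(s)+U_s\gamma(t).$$

This is the sheared Cauchy equation of [HP3], which we solve without measurability. The operator $\int_0^1U_\tau\,d\tau$ is unipotent, so we can choose a form $G$ with $\int_0^1U_\tau G\,d\tau=\gamma(1)$. Then $\gamma_0(s)=\gamma(s)-\int_0^sU_\tau G\,d\tau$ satisfies the same equation, and $\gamma_0(1)=0$. Hence $\gamma_0(s)=\gamma_0(s+1)=U_1\gamma_0(s)$. It follows that $\gamma_0(s)$ is a multiple of $Y^r$, and then that it is additive in $s$.

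The substitution $Y\mapsto Y-X/s$ takes $(X,X+sY)$ to $(X,sY)$. Therefore $s^{\mu_{i+1}}\psi(s)$ is the value of the form $\gamma(s)$ at $(1,-1/s)$. A monomial $X^pY^{r-p}$ of $G$ contributes
$$\int_0^s(1-\tau/s)^p(-s)^{p-r}\,d\tau=\pm\frac{s^{p+1-r}}{p+1}.$$
Multiplying by $s^r$, we obtain for each $i<n$
$$s^{\mu_i}\psi(s)=\zeta_i(s)+\sum_{p=1}^{\mu_i-\mu_{i+1}}c_{ip}\,s^{p+1},\qquad\zeta_i\text{ additive}.\tag{12}$$

By (12), $\psi$ is a finite sum of functions $\psi_d$, $d\in\mathbb Z$, with $\psi_d(2s)=2^d\psi_d(s)$. Such a decomposition is unique. So if $\psi_d\ne0$, then (12) gives
$$\mu_i+d\ \ge\ 1\ \ge\ \mu_{i+1}+d\qquad\text{for all }i<n.$$
This means that $\mu+d=(1+p,1,\dots,1,1-q)$ with $p,q\ge0$. Equation (12) for $i=1$ now gives
$$t^\mu\psi_d(\det t)=\begin{cases}c_{1p}\,t_1^p\,t_n^{-q}\det t,&p\ge1,\\ t_n^{-q}\,\zeta_1(\det t),&p=0.\end{cases}$$

Up to normalization, $\ell\operatorname{pr}(x^p\otimes\xi^q)=x_1^p\xi_n^q$. Evaluating on $F=[t_1e_1,\dots,t_ne_n]$ shows that the two expressions above are the functions $\ell\Phi(t)$ belonging to a multiple of $m^{p,q}$ and to some $m_\zeta^{0,q}$, respectively. Since $\psi$ determines $f$, the Claim and Theorem C follow. ∎
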